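\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\mc}{mc}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\QLP}{\mathcal{Q}^{\sf LP}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\head}[1]{\vspace{2mm}\noindent\textbf{#1}}

\title{Logarithmic Bounds for Sampling by Edge Connectivity\\ and Two-Stage Robust Multicut}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the random subgraph of an $n$-vertex capacitated graph that keeps each edge $e$ independently with probability $\min\{1,\rho c_e/\theta_e\}$, where $c_e$ is its capacity and $\theta_e$ is the edge connectivity of its endpoints. We show that, after reweighting, a rate $\rho=O(\log n/\epsilon^2)$ preserves every cut within a factor $1\pm\epsilon$ with high probability. This proves a 2010 conjecture of Hariharan and Panigrahi. The best previous rate was $O(\log^2 n/\epsilon^2)$, and our dependence on $n$ is optimal. We treat the sampling rule as an instance of the near-integral rounding that El Housni, Foussoul and Goyal use for bilinear programs over packing polytopes, and we control the exponentially many constraints by an entropy inequality that covers all scales of connectivity at once. As an application, we give an LP-based $O(\log r)$-approximation for $k$-robust and $k$-max-min multicut with $r$ terminal pairs. This improves the $O(\log^2 n/\log\log n)$ ratio of Gupta, Nagarajan and Ravi and matches the classical ratio for multicut without uncertainty. If the scenarios are described by $p$ matroids and $q$ knapsack constraints, the ratio is $O((p+q)\log r)$.
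\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a simple undirected graph with $n\ge2$ vertices and positive rational capacities $c$. For $S\subseteq V$, let $\delta(S)$ be the set of edges with exactly one end in $S$. The \emph{connectivity} of two distinct vertices is
$$\theta(u,v):=\min\{c(\delta(S))\mid u\in S,\ v\notin S\},$$
and we write $\theta_e=\theta(u,v)$ for an edge $e=uv$. Our first subject is the following sampling rule with rate $\rho$. Independently for each $e\in E$, set
\begin{equation}
\label{eq:cs}\tag{CS}
\tilde c_e=\begin{cases}c_e/p_e&\text{with probability }p_e,\\ 0&\text{otherwise,}\end{cases}
\qquad\text{where}\quad \min\Big\{1,\frac{\rho c_e}{\theta_e}\Big\}\le p_e\le1.
\end{equation}
We call $\tilde c$ an \emph{$\epsilon$-sparsifier} if $|\tilde c(\delta(S))-c(\delta(S))|\le\epsilon\,c(\delta(S))$ for all $S\subseteq V$. The question is how large $\rho$ must be for this to hold with high probability.

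Bencz\'ur and Karger \cite{BK} show that $\rho=O(\log n/\epsilon^2)$ suffices if $\theta_e$ is replaced by the strength of $e$. Spielman and Srivastava \cite{SS} obtain the same rate with effective conductances. Both quantities are at most $\theta_e$, and each can be smaller by a factor $\Omega(n)$ (see \cite{FH}). Connectivity is the natural limit for rules of this kind, since no $\epsilon$-sparsifier can give $e$ a capacity above $(1+\epsilon)\theta_e$. Bencz\'ur and Karger asked whether it can be used. Fung and Harvey \cite{FH} and Hariharan and Panigrahi \cite{HP} independently showed that it can, with $\rho=O(\log^2n/\epsilon^2)$; the joint version is \cite{FHHP}. Hariharan and Panigrahi \cite[Section 1.1]{HP} conjectured that the extra factor $\log n$ can be removed. To our knowledge the rate has not been improved since. Sparsifiers with only $O(n/\epsilon^2)$ edges can be built by other methods (Batson et al.\ \cite{BSS}), but \ref{eq:cs} remains a standard tool because it needs only lower estimates of connectivities. It is used, for example, in the graph sketches of Ahn et al.\ \cite{AGM} and in the recent turnstile algorithm of Lin et al.\ \cite{LMW}, whose analysis also carries the factor $\log^2 n$.

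Our second subject is the two-stage robust multicut problem. We are given terminal pairs $(s_i,t_i)$ for $i\in[r]$, a down-closed family of scenarios $\Omega\subseteq2^{[r]}$, and an inflation factor $\lambda\ge1$. For $D\subseteq[r]$, let $\mc_G(D)$ be the least capacity of an edge set whose removal from $G$ separates every pair in $D$. Some edges are removed today. Tomorrow a scenario is revealed, and its pairs must be separated at $\lambda$ times the price. The problem is
\begin{equation}
\label{eq:rm}\tag{RM}
z_{\sf RM}=\min_{E_0\subseteq E}\ c(E_0)+\lambda\,\Q(G-E_0),
\qquad\text{where}\quad \Q(G):=\max_{D\in\Omega}\ \mc_G(D).
\end{equation}
Finding a scenario that attains $\Q(G)$ is the \emph{max-min multicut} problem. When $\Omega$ consists of all sets of size at most $k$, we speak of $k$-robust and $k$-max-min multicut.

Dhamdhere et al.\ \cite{DGRS} introduced robust covering problems with explicitly listed scenarios, and Feige et al.\ \cite{FJMM} introduced the $k$-robust model. Gupta, Nagarajan and Ravi \cite{GNR1} give nearly optimal ratios in this model for set cover, Steiner tree, Steiner forest and minimum cut. Multicut is the case they leave open. Their ratio is $O(\log^2n/\log\log n)$, whereas Garg et al.\ \cite{GVY} achieve $O(\log r)$ without uncertainty. For scenarios given by matroids and knapsacks, and more generally by $p$-systems and knapsacks, the ratios of \cite{GNR2} contain the deterministic competitive ratio of online multicut as a factor. The bound quoted for it in \cite{GNR1} is $O(\log^3n\log\log n)$.

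In both problems the known bound has a second logarithmic factor. We remove it from both by means of one rounding lemma.

\subsection{Our Contributions}

\subsubsection{A Logarithmic Rate for \ref{eq:cs}.}

\head{Sampling Theorem.} We prove the conjecture of Hariharan and Panigrahi, with no restriction on the range of the capacities.

\begin{theorem}
\label{th:cs}
Let $0<\epsilon\le1$, $\gamma>0$ and $\rho\ge32(124+\gamma)\ln n/\epsilon^2$. Then \ref{eq:cs} produces an $\epsilon$-sparsifier with probability at least $1-n^{-\gamma}$. If $p_e=\min\{1,\rho c_e/\theta_e\}$ for all $e$, the expected number of edges kept is at most $\rho(n-1)$.
\end{theorem}

\noindent A rate of order $\log n$ is necessary (Section~\ref{sec:counting}). We have not tried to optimize constants.

\head{Relation to Near-Integral Rounding.} Our starting point is an idea of El Housni, Foussoul and Goyal \cite{EFG}. Given a packing polytope with $m$ constraints, they let $\theta_i$ be the largest value of the $i$-th coordinate on the polytope, and round each coordinate independently to $0$ or $\theta_i/\rho$. A union bound shows that $\rho=O(\log m/\log\log m)$ keeps the rounded point feasible. The demand vectors that satisfy the cut condition in $G$ form a packing polytope whose coordinate maxima are the connectivities. The rule \ref{eq:cs}, although older than \cite{EFG}, is the same rounding on this polytope. Here $m$ is exponential in $n$, and we show that the rounding behaves as if $m$ were polynomial. The new ingredient is a bound on the entropy of a random cut, summed over all scales of connectivity (Lemma~\ref{lm:entropy}).

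\subsubsection{A Logarithmic Approximation for \ref{eq:rm}.}

\head{Algorithms.} Suppose that $\Omega$ consists of the sets that are independent in $p$ matroids, given by independence oracles, and satisfy $q$ knapsack constraints. Assume $p+q\ge1$ and $r\ge2$.

\begin{theorem}
\label{th:mm}
A randomized polynomial-time algorithm finds a scenario $D\in\Omega$ such that $\Q(G)\le O((p+q)\log r)\cdot\E[\mc_G(D)]$.
\end{theorem}

\begin{theorem}
\label{th:rm}
Problem \ref{eq:rm} has a deterministic polynomial-time $O((p+q)\log r)$-approximation algorithm.
\end{theorem}

\noindent In particular, both $k$-robust and $k$-max-min multicut have an $O(\log r)$-approximation. For $k=r$, problem \ref{eq:rm} is ordinary multicut, so a better ratio would also improve on \cite{GVY}.

\head{Relation to LP Restrictions and Affine Policies.} The algorithms follow the plan of \cite{EFG}: linearize the bilinear problem of the adversary, round the linear program to a near-integral point, and dualize it to get an LP for the two-stage problem. Used directly, this plan loses $\log n/\log\log n$ in routing the rounded demands and another $\log r$ in passing from fractional to integral multicuts. We do not route the rounded demands. We only show that they satisfy the cut condition, which already bounds the \emph{integral} multicut from below. One logarithmic factor then pays for both steps. As in \cite{EFG}, the second-stage policy is affine: every pair has a fixed set of edges, which is bought if the pair appears.

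\section{A Logarithmic Rate for Sampling by Connectivity}
\label{sec:cs}

In this section we prove Theorem~\ref{th:cs}. For a vector $a$ and an index set $A$, we write $a(A)=\sum_{i\in A}a_i$. Given pairs $(s_i,t_i)$ of distinct vertices, let $\theta_i=\theta(s_i,t_i)$, and let $\sep(S)$ be the set of indices $i$ such that $S$ contains exactly one of $s_i,t_i$. The pairs may repeat and need not be edges. The graph need not be connected.

\begin{lemma}[Structural Property]
\label{lm:structural}
Suppose that the pairs have $N$ distinct endpoints. Let $\rho>0$ and $0<\epsilon\le1$, and let $\xi_1,\dots,\xi_r$ be independent random variables with $0\le\xi_i\le\theta_i/\rho$ and $\E\xi_i=d_i$. With probability at least $1-N^{124}e^{-\epsilon^2\rho/8}$,
\begin{equation}
\label{eq:structural}
\big|\xi(\sep(S))-d(\sep(S))\big|\le\epsilon\,\big(d(\sep(S))+c(\delta(S))\big)\qquad\text{for all }S\subseteq V.
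\end{equation}
\end{lemma}

We prove this by bounding how much a violating set can reveal about the sample. Entropy $H$ and mutual information $I$ are measured with natural logarithms. For a random set $S\subseteq V$, let $Y_{uv}$ be the indicator that $S$ contains exactly one of $u,v$. For an edge $e=uv$ we write $Y_e=Y_{uv}$.

\begin{lemma}[Multiscale Entropy Bound]
\label{lm:entropy}
Let $C>0$, and let $S\subseteq V$ be a random set that always satisfies $c(\delta(S))\le C$. For each integer $j$, let $\tau_j=2^{-j}C$ and $Z_j=(Y_{uv}\mid\theta(u,v)\ge\tau_j)$. Then
$$\sum_{j\ge0}\tau_jH(Z_j)\le240\,C\ln n.$$
\end{lemma}

We will use Gomory--Hu trees \cite{GH} several times. Such a tree $\Gamma$ has vertex set $V$. Removing a tree edge $a$ splits $V$ in two; the edges of $G$ between the two parts form the \emph{fundamental cut} of $a$, whose capacity we denote by $b_a$. For all $u\ne v$, the least $b_a$ on the tree path from $u$ to $v$ equals $\theta(u,v)$. Every capacitated graph has such a tree.

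\head{Entropy Along a Path.} If $S$ separates $u$ from $v$, it cuts an edge on every $u$--$v$ path. Learning $Y_{uv}$ must therefore give information about those edges, unless they were likely to contain a cut edge in any case.

\begin{lemma}
\label{lm:path}
If $Y,X_1,\dots,X_k$ are $\{0,1\}$-valued random variables with $Y\le\sum_lX_l$, then
$$H(Y)\le\sum_{l=1}^k\big(I(X_l;Y)+2\,\E X_l\big).$$
\end{lemma}
\begin{proof}
Let $\pi=\PP(Y=1)$, which we may assume positive. Let $x_l=\E X_l$ and $a_l=\E[X_l\mid Y=1]$. Then $\sum_la_l\ge1$ and $\sum_lx_l\ge\pi$. The information $I(X_l;Y)$ is the average over $Y$ of the relative entropy between the conditional and unconditional laws of $X_l$. Hence $I(X_l;Y)\ge\pi\,\mathrm{KL}(a_l\|x_l)$, where $\mathrm{KL}$ is the relative entropy of Bernoulli laws. For every real $s$, the variational formula for relative entropy gives
$$\mathrm{KL}(a\|x)\ge sa-\ln(1-x+xe^s)\ge sa-x(e^s-1).$$
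With $s=\ln(1/\pi)$ we get $I(X_l;Y)\ge a_l\pi\ln(1/\pi)-x_l$. Summing over $l$,
$$\pi\ln(1/\pi)\le\sum_l\big(I(X_l;Y)+x_l\big).$$
The lemma follows because $H(Y)\le\pi\ln(1/\pi)+\pi$.
\end{proof}

\head{Linking Well-Connected Vertices.} Next we link all well-connected vertices by paths of small total length. An ordinary Steiner forest is not enough, because the two ends of each path must themselves be well connected. For edge lengths $w\ge0$, let $\dist_w$ denote shortest-path distance.

\begin{lemma}
\label{lm:link}
For all $\tau>0$ and $w\in\mathbb R_+^E$, there is a set $F$ of vertex pairs such that
\begin{enumerate}
\item[(i)] $\theta(u,v)\ge\tau/4$ for every $uv\in F$;
\item[(ii)] any two vertices with connectivity at least $\tau$ in $G$ are joined by a path in $(V,F)$;
\item[(iii)] $\sum_{uv\in F}\dist_w(u,v)\le8\,c^Tw/\tau$.
\end{enumerate}
\end{lemma}

\noindent The proof uses the moat-growing argument of Agrawal et al.\ \cite{AKR} and Goemans and Williamson \cite{GW} in the following form, which is proved in Appendix~\ref{app:moats}.

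\begin{lemma}
\label{lm:moats}
Consider a graph with capacities $c$ and lengths $w\ge0$, and a set $\mathcal R$ of vertex pairs, each of connectivity at least $\sigma>0$. There are a number $\Lambda\ge0$ and lengths $w'\ge0$ such that
\begin{enumerate}
\item[(a)] $c^Tw'\le c^Tw-\sigma\Lambda$;
\item[(b)] $\dist_w(u,v)\le\dist_{w'}(u,v)+2\Lambda$ for all vertices $u,v$;
\item[(c)] some forest of $w$-length at most $2\Lambda$ connects every pair of $\mathcal R$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lm:link}]
Root a Gomory--Hu tree of $G$. Call \emph{blocks} the components that remain when the tree edges with $b_a<\tau/4$ are deleted. Two vertices lie in the same block exactly when their connectivity is at least $\tau/4$. For a block $W$, let $U_W$ be the union of $W$ and all blocks below it. Then $c(\delta(U_W))<\tau/4$.

We process the blocks one at a time, each after all blocks below it. We maintain lengths $\tilde w\ge0$, initially equal to $w$, with the invariant
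\begin{equation}
\label{eq:invariant}
\dist_{\tilde w}(u,v)\ge\dist_w(u,v)\quad\text{whenever $u$ and $v$ lie in unprocessed blocks.}
\end{equation}
To process $W$, write $U=U_W$, and let $\mathcal R$ be the set of pairs in $W$ whose connectivity in $G$ is at least $\tau$. A subset of $U$ loses at most $c(\delta(U))$ of its boundary capacity when we pass from $G$ to the induced subgraph $G[U]$. So these pairs have connectivity at least $3\tau/4$ in $G[U]$. Apply Lemma~\ref{lm:moats} to $G[U]$, $\tilde w$ and $\mathcal R$ with $\sigma=3\tau/4$, and obtain $\Lambda_W$, $w'$ and a forest.

For each tree of the forest, double its edges, follow an Euler tour, and list the vertices of $W$ in order of first visit. Add the consecutive pairs of each list to $F$. These pairs satisfy (i), and they connect every pair of $\mathcal R$. Their $\tilde w$-distances sum to at most $4\Lambda_W$. By \eqref{eq:invariant}, so do their $w$-distances.

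Now replace $\tilde w$ by $w'$ on the edges of $G[U]$, and add $\Lambda_W$ to the length of every edge of $\delta(U)$. All vertices that remain unprocessed lie outside $U$. A path between two of them crosses $\delta(U)$ twice for each visit to $U$, and so pays an additional $2\Lambda_W$ per visit. By (b), the part of the path inside $U$ during a visit can be replaced by a path whose old length exceeds the new length of that part by at most $2\Lambda_W$. Thus distances between vertices outside $U$ do not decrease, and \eqref{eq:invariant} is preserved.

By (a), the update lowers $c^T\tilde w$ by at least $(3\tau/4-\tau/4)\Lambda_W$. As $c^T\tilde w$ stays nonnegative, $\sum_W\Lambda_W\le2c^Tw/\tau$, which gives (iii). Finally, every pair of connectivity at least $\tau$ lies within a block, so (ii) holds.
\end{proof}

\head{Summing Over the Scales.} The last two results charge the entropy at each scale to information about single edges. The information available about an edge is limited, so the charges telescope.

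\begin{proof}[Proof of Lemma~\ref{lm:entropy}]
We first show that, for every distribution of $S$ and every $j$,
\begin{equation}
\label{eq:onescale}
\tau_jH(Z_j)\le8\sum_{e\in E}c_e\big(I(Y_e;Z_{j+2})+2\,\E Y_e\big).
\end{equation}
Apply Lemma~\ref{lm:link} with $\tau=\tau_j$ and $w_e=I(Y_e;Z_{j+2})+2\E Y_e$. By (ii), each coordinate of $Z_j$ is a sum modulo $2$ of variables $Y_{uv}$ with $uv\in F$. Hence $H(Z_j)\le\sum_{uv\in F}H(Y_{uv})$. By (i), each of these $Y_{uv}$ is a coordinate of $Z_{j+2}$, so $I(Y_e;Y_{uv})\le I(Y_e;Z_{j+2})$ for all $e$. Lemma~\ref{lm:path}, applied to the edges of a $w$-shortest $u$--$v$ path, now gives $H(Y_{uv})\le\dist_w(u,v)$. Together with (iii), this proves \eqref{eq:onescale}.

Note that $Z_j$ determines $Z_{j-1}$. Also $Z_{-1}$ is constant, since $S$ never separates a pair of connectivity at least $2C$. Let $h_j=H(Z_j\mid Z_{j-1})$. Apply \eqref{eq:onescale} to the conditional law of $S$ given each value of $Z_{j-1}$, and average. Since $\sum_ec_e\E Y_e\le C$, we obtain
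$$\tau_jh_j\le8\sum_{e\in E}c_e\big(H(Y_e\mid Z_{j-1})-H(Y_e\mid Z_{j+2})\big)+16C.$$
Let $J=\lceil\log_2n\rceil$. When we sum over $0\le j<J$, at most three positive terms survive for each edge, and each is at most $H(Y_e)$. Therefore
\begin{equation}
\label{eq:telescope}
\sum_{j=0}^{J-1}\tau_jh_j\le24\sum_{e\in E}c_eH(Y_e)+16JC.
\end{equation}
A Bernoulli variable with mean $x$ has entropy at most $x\ln(1/x)+x\le2x\ln n+n^{-2}$. Edges with $c_e>C$ are never cut, and there are at most $n^2/2$ other edges. Hence
$$\sum_{e\in E}c_eH(Y_e)\le2C\ln n+C/2.$$
The remaining scales contribute $\sum_{j\ge J}\tau_jh_j\le\tau_JH(S)\le(C/n)\,n\ln2\le C$. With \eqref{eq:telescope} and $n\ge2$, this yields
$$\sum_{j\ge0}\tau_jh_j\le(48\ln n+16J+13)\,C\le120\,C\ln n.$$
By the chain rule $H(Z_j)=h_0+\dots+h_j$, so $\sum_{j\ge0}\tau_jH(Z_j)=2\sum_{j\ge0}\tau_jh_j$.
\end{proof}

To pass from entropy to concentration, we bound the bias of a choice that depends on the sample by the information it contains. This device is due to Russo and Zou \cite{RZ}; Asadi et al.\ \cite{AAV} give a multiscale version. The use of splitting-off in this subject comes from \cite{FH,HP}.

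\begin{proof}[Proof of Lemma~\ref{lm:structural}]
We first reduce to the case $N=n$. Scale the capacities to even integers, scale $\xi$ by the same factor, and view $G$ as a multigraph with even degrees. We use the splitting-off theorem of Lov\'asz \cite{Lov} and Mader \cite{Mad}: in such a multigraph, the edges at any vertex $v$ can be paired so that replacing each pair $uv,vu'$ by $uu'$, and discarding loops, preserves the connectivity between all vertices other than $v$. This operation keeps all degrees even and increases no cut. Apply it in turn to every vertex that is not an endpoint of a pair, delete these vertices, and merge parallel edges. The new graph has $N$ vertices and the same values $\theta_i$, and \eqref{eq:structural} for it implies \eqref{eq:structural} for $G$.

So assume $N=n$. Pairs with $\theta_i=0$ have $\xi_i=d_i=0$ and can be discarded. Then \eqref{eq:structural} is trivial when $c(\delta(S))=0$. Fix $C>0$ and a sign $\sigma\in\{-1,1\}$. For $A\subseteq[r]$ let
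$$\Delta(A)=\sigma\big(\xi(A)-d(A)\big)-\epsilon\,d(A).$$
Let $\mathcal B$ be the event that some $S$ with $c(\delta(S))\le C$ has $\Delta(\sep(S))>\epsilon C/2$, and let $\beta=\PP(\mathcal B)$. We claim that
\begin{equation}
\label{eq:bad}
\beta\le n^{120}e^{-\epsilon^2\rho/8}.
\end{equation}

Let $\tau_j=2^{-j}C$, $L_j=\{i\mid\tau_j\le\theta_i<2\tau_j\}$ and $\alpha_j=\epsilon\rho/(2\tau_j)$ for $j\ge0$. For $i\in L_j$ we have $0\le\alpha_j\xi_i\le\epsilon\le1$. Since $e^x\le1+x+x^2$ for $|x|\le1$,
$$\E e^{\sigma\alpha_j\xi_i}\le1+(\sigma+\epsilon)\alpha_jd_i\le e^{(\sigma+\epsilon)\alpha_jd_i}.$$
By independence,
\begin{equation}
\label{eq:mgf}
\E e^{\alpha_j\Delta(A)}\le1\qquad\text{for every fixed }A\subseteq L_j.
\end{equation}

Assume $\beta>0$, and write $\E_{\mathcal B}$ for expectation conditioned on $\mathcal B$. On $\mathcal B$, let $S$ be the first witness in a fixed ordering of the subsets of $V$. Under the conditional law, $S$ is a random set as in Lemma~\ref{lm:entropy}, and all entropies below refer to this law. Let $A_j=\sep(S)\cap L_j$, which is a function of $Z_j$, and let $\mu_j$ be its law. By \eqref{eq:mgf},
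$$\E_{\mathcal B}\big[\mu_j(A_j)\,e^{\alpha_j\Delta(A_j)}\big]\le\frac1\beta\,\E\Big[\sum_{A\subseteq L_j}\mu_j(A)\,e^{\alpha_j\Delta(A)}\Big]\le\frac1\beta.$$
Taking logarithms and using Jensen's inequality,
$$\alpha_j\,\E_{\mathcal B}\Delta(A_j)\le H(A_j)+\ln(1/\beta)\le H(Z_j)+\ln(1/\beta).$$
Every $i\in\sep(S)$ has $0<\theta_i\le C$, so the sets $A_j$ partition $\sep(S)$. Summing over $j$ and applying Lemma~\ref{lm:entropy}, we get
$$\frac{\epsilon C}2\le\E_{\mathcal B}\Delta(\sep(S))\le\frac2{\epsilon\rho}\sum_{j\ge0}\tau_j\Big(H(Z_j)+\ln\frac1\beta\Big)\le\frac{2C}{\epsilon\rho}\Big(240\ln n+2\ln\frac1\beta\Big).$$
This rearranges to \eqref{eq:bad}.

If \eqref{eq:structural} fails for a set $S$, then $\mathcal B$ occurs for one of the two signs and for the integer power of two $C$ with $C/2<c(\delta(S))\le C$. If $e$ is an edge of largest capacity in $\delta(S)$, then $c_e\le C\le n^2c_e$. So there are at most $|E|(2\log_2n+1)\le n^3$ possible values of $C$. A union bound over at most $2n^3\le n^4$ events completes the proof.
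\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:cs}]
Edges with $p_e=1$ cause no error. Take the remaining edges as the pairs, and let $\xi_e=\tilde c_e$. Then $0\le\xi_e\le\theta_e/\rho$ and $d_e=c_e$, so $d(\sep(S))\le c(\delta(S))$. By Lemma~\ref{lm:structural} with $\epsilon/2$ in place of $\epsilon$, the vector $\tilde c$ is an $\epsilon$-sparsifier except with probability $n^{124}e^{-\epsilon^2\rho/32}\le n^{-\gamma}$.

The size bound follows from the known inequality $\sum_ec_e/\theta_e\le n-1$. To see it, assign each edge $e$ to a Gomory--Hu tree edge $a$ with $b_a=\theta_e$ on the tree path between its ends. The edges assigned to $a$ lie in its fundamental cut, so together they contribute at most $1$.
\end{proof}

In \cite{FH,HP}, an edge of integer capacity is split into unit copies, which are sampled separately. Since Lemma~\ref{lm:structural} allows repeated pairs, the same proof applies to those versions of the rule.

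\section{Relation to Cut Counting}
\label{sec:counting}

The earlier analyses rest on an extension of Karger's cut-counting theorem \cite{Kar}. It states that, for $\alpha\ge1$, the cuts of capacity at most $\alpha\tau$ have at most $n^{2\alpha}$ distinct intersections with the set of edges of connectivity at least $\tau$ \cite{FH,HP}. In our terms, this amounts to a bound of $2C\ln n$ on \emph{each term} $\tau_jH(Z_j)$. About $\log n$ scales matter, which explains the second logarithm in the earlier rate. Lemma~\ref{lm:entropy} says that the \emph{whole sum} obeys the same bound, up to a constant factor.

Conversely, Lemma~\ref{lm:entropy} implies the counting theorem with a larger constant in the exponent. Choose one set of cut capacity at most $C$ for each possible value of $Z_j$, and let $S$ be uniform among them. The lemma shows that there are at most $n^{240\cdot2^j}$ such values.

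The complete graph with unit capacities shows that both of our bounds have the right order in $n$. If $S$ is a uniformly random single vertex, $n\ge3$ and $C=n-1$, then $\tau_0H(Z_0)=C\ln n$. Moreover, \ref{eq:cs} with the smallest allowed probabilities keeps each edge with probability $\rho/(n-1)$. For $\rho\le\frac12\ln n$, the resulting random graph has an isolated vertex with probability tending to one.

\section{From Sampling by Connectivity to Robust Multicut}
\label{sec:rm}

In this section we prove Theorems~\ref{th:mm} and~\ref{th:rm}. Write the knapsack constraints as $\sum_{i\in D}R_{li}\le1$ for $l\in[q]$, where $R\ge0$. We discard the pairs that belong to no scenario, so that every singleton is in $\Omega$. Let
$$\U:=\big\{\omega\in[0,1]^r\ \big|\ R\omega\le\mathbf 1,\ \ \omega(A)\le\operatorname{rank}_l(A)\ \text{ for all }l\in[p],\ A\subseteq[r]\big\}.$$
This polytope is down-closed and contains the indicator vector of every scenario. Linear functions can be optimized over it in polynomial time \cite{GLS}. We set
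$$\rho:=\lceil1024\ln(2r)\rceil,\qquad\kappa:=\min\{8(p+q+1),\,r\}.$$

Let $\X\subseteq\mathbb R_+^r$ be the set of demand vectors that can be routed simultaneously in $G$ as a multicommodity flow. By the max-flow min-cut theorem, $\theta_i=\max_{f\in\X}f_i$. By LP duality, the fractional version of $\Q(G)$ is the bilinear program $\max\{f^T\omega\mid f\in\X,\ \omega\in\U\}$. We linearize it as in \cite{EFG}, but with the demands divided by $\rho$:
$$\QLP(G):=\max\Big\{\frac1\rho\sum_{i=1}^r\theta_i\omega_i\ \Big|\ \omega\in\U,\ \ \Big(\frac{\theta_i\omega_i}\rho\Big)_{i\in[r]}\in\X\Big\}.$$
For edge lengths $y\ge0$, define
$$\varphi_G(y):=\max_{\omega\in\U}\ \sum_{i=1}^r\theta_i\,\big(1-\dist_y(s_i,t_i)\big)^+\,\omega_i.$$
Write $\QLP(G)$ with path flows, and move the capacity constraints into the objective with multipliers $y$. Each demand is then routed along a $y$-shortest path. Since $\U$ is down-closed, the pairs at distance more than $1$ can be given $\omega_i=0$. Strong duality gives
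\begin{equation}
\label{eq:dual}
\QLP(G)=\min_{y\ge0}\ \Big\{c^Ty+\frac1\rho\,\varphi_G(y)\Big\}.
\end{equation}

\head{Rounding the Lengths.} We use the theorem of Garg et al.\ \cite{GVY}: given lengths $y\ge0$ under which each of at most $r$ pairs is at distance at least $1$, one can find in polynomial time a multicut for these pairs of capacity at most $4\ln(r+1)\,c^Ty$.

\begin{lemma}
\label{lm:policy}
Given $y\ge0$, one can find in polynomial time edge sets $E_0,E_1,\dots,E_r$ such that removing $E_0\cup E_i$ separates $s_i$ from $t_i$ for each $i$, and
$$c(E_0)\le2\rho\,c^Ty,\qquad\sum_{i\in D}c(E_i)\le2\varphi_G(y)\quad\text{for all }D\in\Omega.$$
\end{lemma}
\begin{proof}
Apply the theorem just quoted to the lengths $2y$ and the pairs with $\dist_y(s_i,t_i)\ge1/2$. Let $E_0$ be the resulting multicut, and let $E_i=\emptyset$ for these pairs. For every other pair, let $E_i$ be a minimum $s_i$--$t_i$ cut. In both cases $c(E_i)\le2\theta_i(1-\dist_y(s_i,t_i))^+$. The last bound follows because the indicator vector of $D$ lies in $\U$.
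\end{proof}

\head{Rounding the Demands.} A set sampled from a point of $\U$ need not be a scenario, but it contains a scenario of comparable weight. Statements of this kind are known (Yan \cite{Yan}, Chekuri et al.\ \cite{CVZ}). We prove the version we need in Appendix~\ref{app:select}.

\begin{lemma}
\label{lm:select}
Let $\omega\in\U$ and $a\in\mathbb R_+^r$, and let $\tilde D$ contain each $i$ independently with probability $\omega_i$. From $\tilde D$ one can compute in polynomial time a set $D\subseteq\tilde D$ with $D\in\Omega$ such that $\E[a(D)]\ge a^T\omega/\kappa$.
\end{lemma}

Our algorithm for max-min multicut computes an optimal solution $\omega^*$ of $\QLP(G)$, samples $\tilde D$ from $\omega^*$, and returns the set $D$ of Lemma~\ref{lm:select} for the weights $a_i=\theta_i/\rho$.

\begin{lemma}
\label{lm:sandwich}
The scenario $D$ returned by this algorithm satisfies
$$\frac1{2\rho}\,\Q(G)\le\QLP(G)\le6\kappa\,\E[\mc_G(D)]\le6\kappa\,\Q(G).$$
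\end{lemma}
\begin{proof}
Apply Lemma~\ref{lm:policy} to a minimizer $y$ of \eqref{eq:dual}. Every scenario then has a multicut of capacity at most $2\rho c^Ty+2\varphi_G(y)=2\rho\QLP(G)$. This is the first inequality. The last one holds because $D\in\Omega$.

For the middle inequality, consider the near-integral vector $\xi$ with $\xi_i=\theta_i/\rho$ for $i\in\tilde D$ and $\xi_i=0$ otherwise. Its mean $d$ lies in $\X$, so $d(\sep(S))\le c(\delta(S))$ for all $S$. By Lemma~\ref{lm:structural} with $\epsilon=1$ and $N\le2r$, except with probability $(2r)^{124}e^{-\rho/8}\le(2r)^{-4}$ we have
\begin{equation}
\label{eq:cutcond}
\xi(\sep(S))\le3\,c(\delta(S))\qquad\text{for all }S\subseteq V.
\end{equation}
Suppose that \eqref{eq:cutcond} holds, and let $S_1,S_2,\dots$ be the components left by an optimal multicut for $D$. Each pair of $D$ is separated by exactly two of these sets, so
$$2\,\xi(D)\le\sum_l\xi(\sep(S_l))\le3\sum_lc(\delta(S_l))\le6\mc_G(D).$$
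Each unit vector is feasible for $\QLP(G)$. Hence $\theta_i/\rho\le\QLP(G)$ for all $i$, and $\xi(D)\le r\QLP(G)$ even when \eqref{eq:cutcond} fails. By Lemma~\ref{lm:select} and $\kappa\le r$,
$$\frac{\QLP(G)}\kappa\le\E[\xi(D)]\le3\,\E[\mc_G(D)]+\frac{r\,\QLP(G)}{(2r)^4}\le3\,\E[\mc_G(D)]+\frac{\QLP(G)}{2\kappa},$$
which gives the middle inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mm}]
The program $\QLP(G)$ can be solved in polynomial time, using edge-flow variables for $\X$ and a separation oracle for $\U$. By Lemma~\ref{lm:sandwich}, $\Q(G)\le12\kappa\rho\,\E[\mc_G(D)]$.
\end{proof}

\head{Accounting for the First Stage.} In \cite{EFG} the numbers $\theta_i$ do not depend on the first-stage decision. Here they do, since removing edges lowers connectivities. The next lemma shows that the pairs whose connectivity drops by a large factor are cheap to separate. Gupta et al.\ \cite{GNR1} use a Gomory--Hu charging argument for a similar purpose with a single threshold. We need all values of $\theta_i$ at once.

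\begin{lemma}
\label{lm:firststage}
Let $E^*\subseteq E$, and let $\theta'$ denote connectivity in $G'=G-E^*$. There is a set $F$ with $E^*\subseteq F\subseteq E$ and $c(F)\le2c(E^*)$ such that $\theta(u,v)\le4\theta'(u,v)$ whenever $u\ne v$ are connected in $G-F$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be a Gomory--Hu tree of $G'$, with capacities $b$. For $A\subseteq V$, let $\delta_\Gamma(A)$ be the set of edges of $\Gamma$ that leave $A$, and put
$$g(A):=b(\delta_\Gamma(A))+\sum_{v\in A}c\big(E^*\cap\delta(\{v\})\big).$$
An edge of $G'$ that leaves $A$ lies in the fundamental cut of some edge of $\delta_\Gamma(A)$. Hence $c(\delta(A))\le g(A)$, where the cut is taken in $G$.

Scan the tree edges in nondecreasing order of $b$, and maintain a forest that is initially $\Gamma$. Delete the current edge $a$ if both components $A_1,A_2$ created by its deletion would satisfy $g(A_l)\ge4b_a$. Let $K$ be the set of deleted edges, and let $F$ be the union of $E^*$ and the fundamental cuts in $G'$ of the edges of $K$.

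Suppose $K\ne\emptyset$. A component $A$ of the final forest was created when the last edge of $\delta_\Gamma(A)$ was deleted. That edge has the largest capacity in $\delta_\Gamma(A)$, so $g(A)\ge4b_a$ for all $a\in\delta_\Gamma(A)$. Root $\Gamma$, and charge each edge of $K$ to the final component just below it. Each component is charged at most once, so
$$4b(K)\le\sum_Ag(A)=2b(K)+2c(E^*).$$
Thus $b(K)\le c(E^*)$, which also holds if $K=\emptyset$. It follows that $c(F)\le2c(E^*)$.

Now let $u\neq v$ be connected in $G-F$. Their tree path contains no edge of $K$. Let $a$ be an edge of this path with $b_a=\theta'(u,v)$. When $a$ was scanned, its deletion would have created one component containing $u$ and another containing $v$. Since $a$ was kept, one of them has $g(A_l)<4b_a$. Therefore $\theta(u,v)\le c(\delta(A_l))<4\theta'(u,v)$.
\end{proof}

\head{The Linear Program.} Our algorithm for \ref{eq:rm} solves
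\begin{equation}
\label{eq:lprm}\tag{LP-RM}
z_{\sf LP\text{-}RM}=\min_{y\ge0}\ \big\{\rho\,c^Ty+\lambda\,\varphi_G(y)\big\}
\end{equation}
and applies Lemma~\ref{lm:policy} to an optimal $y$. It removes $E_0$ in the first stage, and $\bigcup_{i\in D}E_i\setminus E_0$ when scenario $D$ is revealed. To write \ref{eq:lprm} as a linear program, minimize $\rho c^Ty+\lambda z$ over $y,u,z\ge0$, subject to $u_i+y(P)\ge1$ for every $i$ and every $s_i$--$t_i$ path $P$, and $z\ge\sum_i\theta_iu_i\omega_i$ for every vertex $\omega$ of $\U$. Both families of constraints can be separated in polynomial time, so the ellipsoid method applies \cite{GLS}.

\begin{proof}[Proof of Theorem~\ref{th:rm}]
By Lemma~\ref{lm:policy}, the solution is feasible and its worst-case cost is at most $2z_{\sf LP\text{-}RM}$. It remains to show that $z_{\sf LP\text{-}RM}\le24\kappa\rho\,z_{\sf RM}$.

Let $E^*$ be an optimal first-stage solution of \ref{eq:rm}, and let $G'=G-E^*$. Let $y'$ be a minimizer of \eqref{eq:dual} for the graph $G'$. By Lemma~\ref{lm:sandwich} applied to $G'$,
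\begin{equation}
\label{eq:residual}
\sum_{e\notin E^*}c_ey'_e+\frac1\rho\,\varphi_{G'}(y')=\QLP(G')\le6\kappa\,\Q(G').
\end{equation}
Take $F$ from Lemma~\ref{lm:firststage}. Set $y_e=1$ for $e\in F$ and $y_e=y'_e$ otherwise.

We claim that $\varphi_G(y)\le4\varphi_{G'}(y')$. A pair that is separated by $F$ has $y$-distance at least $1$ and contributes nothing to $\varphi_G(y)$. Any other pair has $\theta_i\le4\theta'(s_i,t_i)$. Moreover, a path of $y$-length less than $1$ avoids $F$, so it is a path of $G'$ with the same $y'$-length. Hence $(1-\dist_y(s_i,t_i))^+\le(1-\dist_{y'}(s_i,t_i))^+$, with the second distance taken in $G'$. This proves the claim.

Using \eqref{eq:residual} and $\lambda\ge1$, we conclude that
\begin{align*}
z_{\sf LP\text{-}RM}&\le2\rho\,c(E^*)+\rho\sum_{e\notin E^*}c_ey'_e+4\lambda\,\varphi_{G'}(y')\\
&\le2\rho\,c(E^*)+24\kappa\rho\lambda\,\Q(G')\\
&\le24\kappa\rho\,z_{\sf RM}.
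\end{align*}
The approximation ratio is therefore at most $48\kappa\rho=O((p+q)\log r)$.
\end{proof}

\section{Conclusion}

We have shown that near-integral rounding at a logarithmic rate approximately preserves the cut condition of an undirected graph. This gives the optimal dependence on $n$ for sparsification by edge connectivity, as conjectured in \cite{HP}. Combined with the linearization of \cite{EFG}, it also gives robust and max-min multicut the ratio $O(\log r)$ of ordinary multicut, for any fixed number of matroid and knapsack constraints. Our proof of Theorem~\ref{th:rm} uses that all edges have the same inflation factor, and we do not know whether the ratio extends to edge-dependent factors. We have also not treated the general $p$-systems of \cite{GNR2}.

\appendix

\section{Proof of Lemma~\ref{lm:moats}}
\label{app:moats}

A \emph{cluster} is a connected component of the spanning subgraph formed by the edges of $w$-length zero. A cluster is \emph{active} if it contains exactly one vertex of some pair of $\mathcal R$. We use induction on the number of clusters. If no cluster is active, then $\Lambda=0$ and $w'=w$ have the required properties.

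Otherwise, let $k\ge1$ be the number of active clusters, and let $m_e\in\{0,1,2\}$ be the number of active clusters $A$ with $e\in\delta(A)$. Every active cluster has $c(\delta(A))\ge\sigma$, so $c^Tm\ge\sigma k$. Let
$$\eta=\min\{w_e/m_e\mid m_e>0\},\qquad\bar w=w-\eta m.$$
Then $\bar w\ge0$, and $\bar w$ has fewer clusters than $w$. By induction we obtain $\bar\Lambda$, $w'$ and a forest $\bar F$ for $\bar w$. We show that $\Lambda=\bar\Lambda+\eta k$ and the same $w'$ work for $w$. Below, clusters are those of $w$.

For (a), we have $c^Tw'\le c^T\bar w-\sigma\bar\Lambda\le c^Tw-\sigma\eta k-\sigma\bar\Lambda$.

For (b), recall that each cluster is connected by edges of length zero. A $\bar w$-shortest $u$--$v$ path $P$ can therefore be chosen to meet each cluster in at most one subpath. Then $m(P)\le2k$, and
$$\dist_w(u,v)\le\dist_{\bar w}(u,v)+2\eta k\le\dist_{w'}(u,v)+2\Lambda.$$

For (c), contract the clusters, and let $F_0$ be an inclusion-minimal subset of $\bar F$ that connects every pair of $\mathcal R$ in the contracted graph. There, $F_0$ is a forest, and by minimality all its leaves are active. The non-isolated vertices of a forest have average degree less than $2$, and the inactive ones among them have degree at least $2$. Hence the degrees of the active clusters sum to at most $2k$, that is, $m(F_0)\le2k$. Adding a zero-length spanning tree of each cluster to $F_0$ gives a forest that connects every pair of $\mathcal R$. Its $w$-length is at most $\bar w(\bar F)+2\eta k\le2\Lambda$. \qed

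\section{Proof of Lemma~\ref{lm:select}}
\label{app:select}

Let $M=a^T\omega$. The heaviest element of $\tilde D$, or the empty set if $\tilde D$ is empty, is a scenario of expected weight at least $M/r$. It remains to achieve $M/(8(p+q+1))$.

Let $\nu_i=\sum_{l=1}^qR_{li}$, so that $\nu^T\omega\le q$. Call $i$ \emph{efficient} if $2qa_i\ge\nu_iM$. If $q=0$, every index is efficient. If $q\ge1$, the other indices contribute at most $M\nu^T\omega/(2q)\le M/2$ to $M$. In both cases,
$$\sum_{i\text{ efficient}}a_i\omega_i\ge M/2.$$

Start with $B=\emptyset$, and scan the efficient indices in nonincreasing order of $a_i$. When the scan reaches $i$, call $i$ \emph{free} if $B\cup\{i\}$ is independent in all $p$ matroids, and \emph{blocked} otherwise. Add $i$ to $B$ if it is free and belongs to $\tilde D$. Halt as soon as $\nu(B)>1$. The last element added to $B$ is a scenario, and so is the rest of $B$. Let $D$ be the heavier of the two, with $D=\emptyset$ if $B=\emptyset$. Then $a(D)\ge a(B)/2$.

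Suppose first that $\nu(B)>1$ occurs with probability at least $1/2$. Then $q\ge1$, and in that event efficiency gives $a(B)\ge M/(2q)$. Hence $\E[a(B)]\ge M/(4q)$.

Otherwise, each efficient index is reached with probability at least $1/2$, so
\begin{equation}
\label{eq:reached}
\sum_ia_i\omega_i\,\PP(i\text{ is free})+\sum_ia_i\omega_i\,\PP(i\text{ is blocked})\ge M/4.
\end{equation}
The event that $i$ is reached and free is independent of the event $i\in\tilde D$. So the first sum equals $\E[a(B)]$. For the second sum, fix the outcome and a number $t>0$, and let $B_t=\{i\in B\mid a_i\ge t\}$. By the order of the scan, a blocked index with $a_i\ge t$ lies in the span of $B_t$ in one of the matroids. Each such span has rank $|B_t|$, and therefore $\omega$-weight at most $|B_t|$. Integrating over $t$,
$$\sum_{i\text{ blocked}}a_i\omega_i\le\int_0^\infty p\,|B_t|\,dt=p\,a(B).$$
With \eqref{eq:reached}, this gives $\E[a(B)]\ge M/(4(p+1))$.

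In either case, $\E[a(D)]\ge M/(8(p+q+1))$. \qed

\end{document}
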